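\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{prob}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\one}{\mathbf{1}}

\title{Dynamic Linear Programming via Dynamic Path Following}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give algorithms that detect when a general linear program undergoing monotone updates changes feasibility or crosses a given objective threshold. Consider $n$ variables, constraints and updates, with polynomially bounded entries and polynomially small error. If the updates are entry changes, deletions, or insertions of sparse constraints or variables, our total time is $\Ot(n^{2.407})$. If arbitrary dense constraints or variables arrive online, it is $\Ot(n^{2.529})$. The best previous bound we know of in either setting is $\Ot(n^3)$, from cutting plane methods. For constraint insertions that respect a tree decomposition of width $\tau$, we obtain deterministic total time $\Ot(n\tau^2)$.

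These results come from a dynamic path-following interior point method, a direction raised by van den Brand, Liu and Sidford. Each step of the method changes one row of a least squares problem, and the whole update sequence takes $\Ot(n)$ steps. For dense insertions we add a way to certify feasibility without ever solving a linear system for the newest constraint.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Interior point methods (IPMs) have recently become a standard tool for \emph{partially dynamic} problems, in which all updates move the optimum in the same direction. Van den Brand, Liu and Sidford \cite{BLS23} introduced the thresholded mincost flow problem, which asks for the first edge insertion after which the optimal cost reaches a given value. They solved it by running a single IPM across the whole update sequence. The problem now has almost-linear time algorithms under insertions \cite{CKLMP24} and under deletions \cite{BCKLMPS24}. So for flows, monitoring a threshold costs little more than solving one static instance.

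For general linear programs (LPs) much less is known. An LP with $n$ variables and constraints can be solved to high accuracy in time $\Ot(n^{2.372})$ \cite{CLS19,ADVXXZ25}. If its constraints arrive one at a time, the best method we know of is to run a cutting plane algorithm \cite{LSW15,JLSW20} and pause it whenever its query point is feasible. This takes $\Ot(n^3)$ time. The dynamic IPMs for flows do not help, because their steps are $\ell_1$ problems, which they solve using the structure of graphs. The fast static LP solvers instead follow a central path using least squares steps. Whether such a method can be made dynamic efficiently was asked in \cite[Sections 1.2 and 2.2]{BLS23}.

Our main result is a dynamic path-following method, and with it subcubic algorithms for partially dynamic linear programming. The method reduces the entire update sequence to $\Ot(n)$ changes of single rows in one least squares problem (Theorem~\ref{thm:ipm}). Combined with dynamic matrix inversion, this gives total time $\Ot(n^{2.407})$ (Theorem~\ref{thm:sparse}). For programs of small treewidth it gives nearly linear time (Theorem~\ref{thm:tw}).

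We also obtain subcubic time when each update is a new dense constraint (Theorem~\ref{thm:dense}). One might have expected a cubic barrier here. The usual way to process a constraint is to multiply it by an inverse Hessian, and the online matrix-vector (OMv) conjecture \cite{HKNS15} says that $n$ online matrix-vector products take $n^{3-o(1)}$ time. Under that conjecture, even maintaining a high-accuracy least squares solution under row insertions takes this long \cite{JPW23}. Our algorithm avoids the online products by looking for a feasible point near a random subspace.

\paragraph{Paper overview.} Section~\ref{sec:results} states the results and Section~\ref{sec:related} discusses earlier work. Section~\ref{sec:overview} explains the ideas and Section~\ref{sec:prelim} collects tools. The IPM is in Section~\ref{sec:ipm}. Section~\ref{sec:ds} implements it for sparse updates and small treewidth, and Section~\ref{sec:dense} handles dense insertions.

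\subsection{Results}\label{sec:results}

We phrase the problem as one of feasibility. An objective threshold is simply one more constraint.

\begin{prob}[Monotone thresholded LP]\label{prob:lp}
We are given $R\ge2$, $\delta\in(0,1)$, and a system $Mx\le b$ over the box $0\le x\le R\one$. All entries of $M$ and $b$ stay in $[-R,R]$. The system undergoes a sequence of updates that are all \emph{tightening} or all \emph{relaxing}.
\begin{itemize}
\item A tightening update inserts a constraint, increases an entry of $M$, or decreases an entry of $b$.
\item A relaxing update inserts a variable, decreases an entry of $M$, or increases an entry of $b$.
\end{itemize}
After each update the algorithm answers yes or no. It may answer yes only if some $x$ in the box has $Mx\le b+\delta\one$, and no only if no $x$ in the box has $Mx\le b$.
\end{prob}

Let $n$ bound the total number of variables, constraints and updates, and let $L=\log(nR/\delta)$. We count arithmetic operations on real numbers, and $\Ot(\cdot)$ hides powers of $\log(nL)$.

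Deleting a variable is a tightening update and deleting a constraint is a relaxing one, after replacing $R$ by $\poly(nR)$. So Problem~\ref{prob:lp} contains both incremental and decremental thresholded mincost flow. For integer data, let $\Delta\ge1$ bound the subdeterminants of $M$. The least achievable maximum violation then has denominator at most $n\Delta$, so any $\delta<1/(n\Delta)$ makes the answers exact.

\begin{theorem}[Sparse updates]\label{thm:sparse}
Let $Z$ be the total number of nonzeros in the inserted constraints or variables. The initial matrix may be dense. Problem~\ref{prob:lp} can be solved with high probability (whp.) in total time $\Ot((nL+Z)\,n^{1.407})$, against an adaptive adversary who sees the outputs. It can be solved deterministically in total time $\Ot((nL+Z)\,n^{1.529})$.
\end{theorem}

\begin{theorem}[Dense insertions]\label{thm:dense}
Problem~\ref{prob:lp} can be solved whp.\ in total time $\Ot(n^{2.529}L^3)$, regardless of $Z$, against an adaptive adversary who sees the yes/no answers. For a tightening sequence fixed in advance, the algorithm can also output a witness $x$ with every yes answer within this time.
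\end{theorem}

Both theorems are proved for the following special form, to which Problem~\ref{prob:lp} reduces (Lemma~\ref{lem:reduce}).

\begin{prob}[Incremental feasibility]\label{prob:inc}
The variables $y\in\R^d$ are subject to the $2d$ \emph{box constraints} $\pm y_i\le R$. Further constraints $a^\top y\le b$, with entries in $[-R,R]$, are given initially or arrive one at a time. There are at most $n$ constraints in all. After each arrival the algorithm answers yes or no. It may answer yes only if some $y$ violates no constraint by more than $\delta$, and no only if the constraints are infeasible.
\end{prob}

\begin{theorem}[Small treewidth]\label{thm:tw}
Suppose we are given a tree decomposition on the variables with $O(n)$ bags of size at most $\tau$, and each constraint comes with a bag containing its support. Then Problem~\ref{prob:inc} can be solved deterministically in total time $\Ot(n\tau^2L)$.
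\end{theorem}

This matches the static bound of Dong, Lee and Ye \cite{DLY21}, whose dependence on $\tau$ has since been improved \cite{GS22}.

\subsection{Related work}\label{sec:related}

\paragraph{Dynamic IPMs.} The algorithms of \cite{BLS23,CKLMP24,BCKLMPS24,KMPS26} build on the $\ell_1$ method of \cite{CKLPPS22}. Variants of them maintain single-source distances \cite{Liu25,CLMW26}. Beyond graphs, multiplicative weights give partially dynamic algorithms for packing and covering LPs \cite{BKS23}. These need nonnegative data, and their time is polynomial in the inverse error.

\paragraph{Linear programming.} Updating the Hessian lazily goes back to Karmarkar \cite{Kar84} and Vaidya \cite{Vai89}, and underlies the fastest static solvers \cite{CLS19,JSWZ21}. Shifting a new constraint into place while recentering is familiar from analytic center cutting plane methods \cite{AV95}. We borrow two implementation devices from static IPMs: finding large coordinates with a sketch and then checking them exactly \cite{BLSS20}, and checking for changes on a dyadic schedule \cite{DLY21}. Section~\ref{sec:dense} uses a homotopy with a working set, in the spirit of those for $\ell_1$-regularized least squares \cite{OPT00}.

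\paragraph{Dynamic linear algebra.} We use the dynamic inverse algorithms of Sankowski \cite{San04} and of van den Brand, Nanongkai and Saranurak \cite{BNS19}. The idea of writing all quantities of interest as entries of one inverse is from \cite{Bra21}. All numerical exponents in this paper, including the static one quoted above, use the matrix multiplication bounds of \cite{LU18,ADVXXZ25}. We do not use the bound $\omega\le9/4$ announced in \cite{OAI26}. Any faster dynamic inverse can be substituted into the proof of Theorem~\ref{thm:sparse}.

\section{Overview}\label{sec:overview}

\subsection{Challenges and alternative approaches}

A natural plan for Problem~\ref{prob:inc} is to follow the analytic center, which minimizes $-\sum_j\log s_j$ over the slacks $s_j$. Each new constraint enters far away and is moved in by a small fraction of its slack at a time. Every move raises the minimum of the barrier, so there are $\Ot(nL)$ moves.

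Each move changes the slacks by $O(1)$ in relative $\ell_2$ norm. The usual analysis of lazy updates applies the triangle inequality: $t$ moves change the slacks by $O(t)$, so up to $t^2$ of them change significantly. That is enough for a static method with $\sqrt n$ iterations. Over $n$ moves it allows $n^{1.5}$ changes to the Hessian, which would cost $n^{2.907}$ with dynamic inversion. A second difficulty is that exact recentering changes every coordinate of the gradient, so it costs $n^2$ per move even if the Hessian is free.

\subsection{Incremental path-following IPM}

We replace each term $-\log s_j$ by its second order Taylor expansion at a stored value of $s_j$. The current point is, by definition, the exact minimizer of this quadratic. It is never written down. Recentering consists of picking the row whose slack is furthest from its stored value and expanding that one term again.

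The main observation is that \emph{$t$ steps change the normalized slacks by $O(\sqrt t)$ rather than $O(t)$} (Lemma~\ref{lem:window}). The reason is monotonicity. Since constraints only tighten, the increase of the potential over a window bounds the Bregman divergence between its two endpoints, and each step raises the potential by $O(1)$. A dyadic counting argument then bounds the number of re-expansions.

Re-expansions also move the point, and one can trigger many others. However, it takes a change of order $\eps$ to trigger one, which accounts for $\eps^2$ in the divergence, while its effect on the potential is only of order $\eps^3$, up to logarithms. For $\eps$ polylogarithmically small, the cascades die out. Applied at a logarithmic number of thresholds, the same count shows that no slack ever strays far from its stored value (Lemma~\ref{lem:invariant}).

\subsection{Data structures}

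For sparse updates, a step changes $O(1)$ entries of a linear system. By the $\sqrt t$ bound, a sketch with $\Ot(t)$ rows finds all slacks that changed significantly in a window of $t$ steps. So each step needs only $\Ot(1)$ entries of the inverse on average.

For dense insertions we let the IPM fall behind by about $k=n^{0.529}$ steps, so that new rows can be processed in batches. Meanwhile we must certify feasibility another way. The divergence bound says that the true displacement is the sum of a vector of $\ell_2$ norm $\sqrt k$ and a vector of $\ell_1$ norm $k$. The first part can be imitated in a random subspace of dimension $\Ot(k)$. The second consists of a few slacks that have grown a lot, and the directions for these can be read from a table. We search for both parts together by solving an $\ell_1$-regularized quadratic program online. Monotonicity again keeps its working set small.

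\subsection{Difficulties towards optimal runtimes}

We do not match the static running time. If the rows to be changed were known in advance, they could be processed in batches in matrix multiplication time. Here each choice depends on the previous ones, and we pay for general dynamic inversion. We also do not exploit having far fewer variables than constraints, as \cite{BLSS20} does statically, and we do not analyze finite precision.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General notation.} We write $z^+=\max\{z,0\}$ and $h(z)=\min\{z^2,|z|\}$. The norm $\|\cdot\|$ is Euclidean, and $\|v\|_{X}=\sqrt{v^\top Xv}$. We fix $\Lambda=\lceil C_0\log(nL)\rceil$ for a sufficiently large constant $C_0$.

\paragraph{Reduction to insertions.}

\begin{lemma}\label{lem:reduce}
Problem~\ref{prob:lp} reduces to Problem~\ref{prob:inc}, with $n$ and $L$ multiplied by constants and with $O(n+Z)$ nonzeros in the constraints that arrive online.
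\end{lemma}
\begin{proof}
We first turn a relaxing sequence into a tightening one. By the minimax theorem,
\[
\gamma:=\min_{0\le x\le R\one}\sum_i(Mx-b)_i^+=\max_{0\le y\le\one}\Big(-b^\top y-R\sum_j(-M^\top y)_j^+\Big).
\]
Consider the following system in variables $y_i,t_j\in[0,nR]$, with one $t_j$ for each present or future column:
\[
y\le\one,\qquad b^\top y+R\,\one^\top t\le-\delta,\qquad -(M^\top y)_j-t_j\le0\ \text{ for each present column } j .
\]
Relaxing updates to $(M,b)$ are tightening updates to this system. It is feasible exactly when $\gamma\ge\delta$, so if it is infeasible we may answer yes. Suppose instead that nonnegative $y,t$ satisfy it within $\delta_1<\delta/(1+nR)$. Then every $x$ in the box has $y^\top(b-Mx)\le b^\top y+R\sum_j(t_j+\delta_1)<0$, so we may answer no.

Now take a tightening sequence. State $0\le x\le R\one$ as explicit constraints, and add a spare variable $\sigma\ge0$ to the left side of each row. An entry update amounts to adding $\alpha x_j+\beta$ to the left side of a row, with $\alpha,\beta\ge0$. We implement it by inserting $\alpha x_j+\beta+\sigma'\le\sigma$, where $\sigma$ is the row's latest spare variable and $\sigma'\ge0$ is unused so far. This preserves feasibility, with all variables at most $4nR^2$. Given a solution with violations at most $\delta_1$, sum each row's chain of inequalities and clip $x$ to its box. The result violates the original rows by at most $\poly(nR)\,\delta_1$.
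\end{proof}

\paragraph{Counting large changes.} A \emph{dyadic interval} is one of the form $[i2^\ell,(i+1)2^\ell]$ with $0\le\ell<\Lambda$. Every interval in $[0,2^{\Lambda-1}]$ with integer endpoints splits into at most $2\Lambda$ dyadic intervals. The next lemma is the chaining argument of Rademacher and Menshov.

\begin{lemma}\label{lem:swing}
Let $p^0,\dots,p^N$ be vectors with $N\le2^{\Lambda-1}$, and let $\theta>0$ and $\kappa_1,\dots,\kappa_N\ge0$. A \emph{swing} is a pair $(j,[t,t'])$ with $|p^{t'}_j-p^t_j|\ge\theta$. Let $\mathcal S$ be a family of swings in which the intervals of each coordinate have disjoint interiors. Suppose that for all $t<t'$,
\[
\sum_j(p_j^{t'}-p_j^t)^2\le\kappa_{t+1}+\dots+\kappa_{t'},
\]
where the sum is over those $j$ that have a swing in $\mathcal S$ containing $[t,t']$. Then $|\mathcal S|\le4\Lambda^3\theta^{-2}\sum_t\kappa_t$.
\end{lemma}
\begin{proof}
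Each swing contains a dyadic interval on which its coordinate changes by at least $\theta/(2\Lambda)$. Distinct swings give distinct pairs of a coordinate and a dyadic interval. For each of the $\Lambda$ lengths, the squared changes of these pairs sum to at most $\sum_t\kappa_t$.
\end{proof}

\paragraph{Cited tools.}

\begin{theorem}[Dynamic inverse \cite{BNS19}]\label{thm:inverse}
There is a deterministic data structure that preprocesses an invertible $n\times n$ matrix in $O(n^{2.373})$ operations and then supports changing an entry, and reading an entry of the inverse, in $O(n^{1.407})$ operations each. The matrix must stay invertible.
\end{theorem}

\begin{theorem}[Rectangular multiplication \cite{LU18}]\label{thm:rect}
Let $k=\lceil n^{0.529}\rceil$. A matrix product with dimensions $n,n,k$, in any order, takes $O(nk^2)$ operations.
\end{theorem}

\begin{lemma}[Gaussian sketches, see \cite{DS01}]\label{lem:gauss}
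Let $G\in\R^{K\times n}$ have independent $N(0,1/K)$ entries.
\begin{enumerate}
\item For fixed $v$ and $\gamma\in(0,1)$, we have $\|G^\top Gv-v\|_\infty\le\gamma\|v\|$ except with probability $O(n)e^{-\Omega(\gamma^2K)}$.
\item For a fixed subspace of dimension at most $K/16$, we have $\frac12\|v\|\le\|Gv\|\le2\|v\|$ for all $v$ in it, except with probability $2e^{-K/32}$. In this case we say that $G$ \emph{embeds} the subspace.
\end{enumerate}
\end{lemma}

\section{Incremental path-following IPM}\label{sec:ipm}

This section gives the IPM for Problem~\ref{prob:inc}. Set
\[
\eps=10^{-6}\Lambda^{-6},\qquad \eta=\eps/20,\qquad \rho=3\Lambda\eps,\qquad C=16nR^2/\eta .
\]
Note that $\rho\le1/4$ and $\rho^2\le\eta$.

The state consists of $n$ rows, each with a vector $a_j\in\R^d$, a right side $c_j$, and a weight $w_j>0$. It determines a point, its slacks, and their \emph{deviations}:
\begin{equation}\label{eq:state}
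y=\arg\min_{y'}\ \frac12\sum_j\big(w_j(c_j-a_j^\top y')-2\big)^2,\qquad s_j=c_j-a_j^\top y,\qquad r_j=w_js_j-1 .
\end{equation}
The Hessian is $H=\sum_jw_j^2a_ja_j^\top$. With $x_j:=w_j(1-r_j)$, optimality of $y$ says that
\begin{equation}\label{eq:opt}
\sum_jx_ja_j=0,\qquad\text{and we have}\qquad x_js_j=1-r_j^2 .
\end{equation}

Initially the box rows have $c_j=R+\delta/2$. All other rows are \emph{empty}, with $a_j=0$ and $c_j=C$. We set $w_j=1/c_j$, so that $y=0$ and $r=0$. The box rows keep $H$ positive definite. Algorithm~\ref{alg:ipm} processes the remaining constraints one at a time, starting with the initial ones. A \emph{step} is one activation, tightening or reweighting, and \emph{time $t$} refers to the state after $t$ steps.

\begin{algorithm}[t]
\caption{Incremental path-following IPM}\label{alg:ipm}
\SetKwProg{Proc}{procedure}{}{}
\Proc{\textsc{Insert}$(a,b)$}{
 \emph{Activate:} take an empty row $j$ and set $a_j\gets a$\;
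 \textsc{Recenter}()\;
 \While{$c_j>b+\delta/2$}{
  \emph{Tighten:} $c_j\gets\max\{b+\delta/2,\ c_j-\eta/w_j\}$\;
  \textsc{Recenter}()\;
 }
 answer yes\;
}
\Proc{\textsc{Recenter}$()$}{
 \While{true}{
  obtain $\tilde r$ with $\|\tilde r-r\|_\infty\le\eps/5$, and let $i$ be the first maximizer of $|\tilde r_i|$\;
  \lIf{$|\tilde r_i|\le\eps$}{\Return}
  \emph{Reweight:} $w_i\gets1/s_i$\;
  \lIf{$w_i>3n/\delta$}{halt, and answer no from now on}
 }
}
\end{algorithm}

\begin{theorem}[IPM guarantees]\label{thm:ipm}
For any choice of the estimates $\tilde r$, Algorithm~\ref{alg:ipm} has the following properties.
\begin{enumerate}
\item $\|r\|_\infty\le\rho$ at all times, and every answer is correct.
\item It takes $O(nL\Lambda^{15})<2^{\Lambda-1}$ steps in total.
\item Let $w,s,r$ refer to time $t$ and $\hat s,\hat r$ to time $t'\ge t$. Then
\[
\|\hat r-r\|^2\le t'-t\qquad\text{and}\qquad\sum_jh\big(w_j(\hat s_j-s_j)\big)\le t'-t .
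\]
\end{enumerate}
\end{theorem}

Call a state \emph{good} if $\|r\|_\infty\le\rho$. In a good state all $s_j$ and $x_j$ are positive. The box rows then have slack at most $3R$, so
\begin{equation}\label{eq:box}
\|y\|_\infty\le2R\qquad\text{and}\qquad H\succeq(4R)^{-2}I .
\end{equation}
A row is reweighted only when $|r_j|\ge4\eps/5$. In particular, empty rows keep $r_j=0$ and $w_j=1/C$.

Our potential is
\[
\Phi=\sum_jq_j(s_j),\qquad q_j(s)=\log w_j-(w_js-1)+\tfrac12(w_js-1)^2 .
\]
Here $q_j$ is the second order expansion of $-\log s$ at $1/w_j$, and its derivative at $s_j$ is $-x_j$. The objective in \eqref{eq:state} differs from $\sum_jq_j$ by a constant, so $y$ minimizes both. In a good state, the Taylor remainder satisfies
\begin{equation}\label{eq:taylor}
|q_j(s_j)+\log s_j|\le\rho^3/2 .
\end{equation}

\begin{lemma}[Single step]\label{lem:step}
Consider a step on row $j$ from a good state. If it is a reweighting, then afterwards $|r_j|\le\eps/10$, every other deviation has changed by at most $\eps/10$, and $\Phi$ has increased by at most $\rho^3/2$. Otherwise every deviation changes by at most $\eps/10$, and $\Phi$ increases by at most $2\eta$.
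\end{lemma}
\begin{proof}
First change the row while holding $y$ fixed. By \eqref{eq:opt}, the gradient of the new objective at $y$ is $\beta w_ja_j$ for a scalar $\beta$, where $w_j,a_j$ are the new values. Moving to the new minimizer does not increase $\Phi$. It changes $r$ by a vector of norm $|\beta|\,\|w_ja_j\|_{H^{-1}}\le|\beta|$, where $H$ is the new Hessian.

A reweighting at fixed $y$ sets $r_j$ to $0$. It changes $x_j$ from $(1-r_j^2)/s_j$ to $1/s_j$, so $|\beta|\le\rho^2\le\eta$. It changes $q_j(s_j)$ to $-\log s_j$, and \eqref{eq:taylor} bounds the increase.

A tightening at fixed $y$ lowers $r_j$ by at most $\eta$, so $|\beta|\le\eta$. An activation at fixed $y$ changes $r_j$ by $|a_j^\top y|/C\le\eta/8$. In this case $|\beta|\le2$, and $\|w_ja_j\|_{H^{-1}}\le\eta/4$ by \eqref{eq:box}. In both cases each deviation changes by at most $2\eta=\eps/10$ in total. At fixed $y$, the term $-r_j+r_j^2/2$ grows by at most $2\eta$.
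\end{proof}

The next lemma is where we use that constraints only tighten.

\begin{lemma}[Window bound]\label{lem:window}
Suppose all states from time $t$ to time $t'$ are good, and mark quantities at time $t'$ with hats. Suppose the window has $U$ reweightings and $T$ other steps, and let $J$ be the set of reweighted rows. Then
\begin{equation}\label{eq:window}
\sum_{j\notin J}(\hat r_j-r_j)^2+\sum_{j\in J}h(\hat s_j/s_j-1)\le24(\eta T+\rho^3U).
\end{equation}
Moreover, if $T_0$ of the steps are activations, then
\begin{equation}\label{eq:lower}
\hat\Phi-\Phi\ge\sum_jx_j(c_j-\hat c_j)-\eta T_0/8-2\rho^3U .
\end{equation}
\end{lemma}
\begin{proof}
Let $\beta_j=\hat q_j(\hat s_j)-q_j(s_j)+x_j(\hat s_j-s_j)$. By \eqref{eq:opt},
\[
\sum_jx_j(s_j-\hat s_j)=\sum_jx_j(c_j-\hat c_j)+\sum_{j\text{ activated}}x_j\,\hat a_j^\top\hat y .
\]
An activated row was empty at time $t$, so $x_j=1/C$ and its term in the last sum is at most $\eta/8$ in absolute value. Hence
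\begin{equation}\label{eq:identity}
\hat\Phi-\Phi\ge\sum_j\beta_j+\sum_jx_j(c_j-\hat c_j)-\eta T_0/8 .
\end{equation}

If $j\notin J$, then $\hat q_j=q_j$ is a quadratic with second derivative $w_j^2$, so $\beta_j=\frac12(\hat r_j-r_j)^2$. If $j\in J$, put $z=\hat s_j/s_j-1$. By \eqref{eq:opt} and \eqref{eq:taylor},
\[
\beta_j\ge z-\log(1+z)-\rho^2|z|-\rho^3 .
\]
For $z>-1$ we have $z-\log(1+z)\ge h(z)/4$ and $\rho^2|z|\le h(z)/8+2\rho^4$. So $\beta_j\ge h(z)/8-2\rho^3$. Substituting into \eqref{eq:identity} gives \eqref{eq:lower}.

For \eqref{eq:window}, note that $x_j(c_j-\hat c_j)\ge0$ for every $j$, and that $\hat\Phi-\Phi\le2\eta T+\rho^3U/2$ by Lemma~\ref{lem:step}. Thus \eqref{eq:identity} gives $\sum_j\beta_j\le3\eta T+\rho^3U/2$. The left side of \eqref{eq:window} is at most $8(\sum_j\beta_j+2\rho^3U)$.
\end{proof}

Now apply Lemma~\ref{lem:swing} to the deviations, with $\theta=\eps/2$. In a window of good states, consider a family of swings as in that lemma such that no row is reweighted during one of its own swings. By \eqref{eq:window}, the family has size at most
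\begin{equation}\label{eq:count}
D(\eta T+\rho^3U),\qquad\text{where } D=384\Lambda^3/\eps^2\text{ satisfies } D\rho^3\le1/16 .
\end{equation}

\begin{lemma}[Deviations stay small]\label{lem:invariant}
Every state up to time $2^{\Lambda-1}$ is good.
\end{lemma}
\begin{proof}
Let $m_t$ be $\|r\|_\infty$ at time $t$, and let $\theta_i=2i\eps$. Suppose $t^*\le2^{\Lambda-1}$ is the first time with $m_{t^*}>\theta_{\Lambda+1}$. By Lemma~\ref{lem:step}, $m_t$ grows by at most $\eps/10$ per step until then. So $m_{t^*}\le\theta_{\Lambda+1}+\eps/10\le\rho$, and all states up to and including $t^*$ are good.

For $1\le i\le\Lambda+1$, let $t_i<t^*$ be the last time before $t^*$ with $m_{t_i}\le\theta_i$, and let $U_i=t^*-t_i\ge1$. Throughout $[t_i,t^*]$ we have $m_t>\theta_i-\eps/10\ge1.9\eps$. So all $U_i$ steps in this window are reweightings. Each of them picks a row with $|r_j|\ge m_t-2\eps/5>\theta_i-\eps/2$.

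Fix $i\le\Lambda$ and consider a step in $[t_{i+1},t^*]$, say on row $j$. Just before it, $|r_j|>\theta_i+3\eps/2$. Go back to time $t_i$, or to the time just after the previous reweighting of $j$ if that is later. At that time $|r_j|\le\theta_i$. This gives $U_{i+1}$ swings inside $[t_i,t^*]$ of the kind counted by \eqref{eq:count}. As $T=0$ in that window, $U_{i+1}\le D\rho^3U_i\le U_i/2$. Hence $U_{\Lambda+1}\le2^{-\Lambda}U_1<1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ipm}]
Consider the first $2^{\Lambda-1}$ steps, or all steps if there are fewer. Let $U$ of them be reweightings and $T$ be other steps. All these states are good by Lemma~\ref{lem:invariant}.

\paragraph{Number of steps.} A row has $|r_j|\le\eps/10$ at time $0$ and just after it is reweighted, and $|r_j|\ge4\eps/5$ just before it is reweighted. So each reweighting ends a swing, and \eqref{eq:count} gives $U\le D\eta T+U/16$. Thus $U\le2D\eta T$ and $2\rho^3U\le\eta T/4$.

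Apply \eqref{eq:lower} to each step separately. At least $T-2n$ steps tighten a row by the full amount $\eta/w_j$, and each of these raises $\Phi$ by at least $(1-r_j)\eta\ge\eta/2$. The total increase of $\Phi$ is therefore at least
\[
\eta(T-2n)/2-\eta n/8-2\rho^3U\ge\eta T/4-2\eta n .
\]
Initially $\Phi\ge-n\log C$. A reweighting multiplies a weight by at most $4/3$, so the halting rule keeps $w_j\le4n/\delta$ and $\Phi\le n\log(4n/\delta)+n$. Hence $\eta T=O(nL)$, and $T+U=O(nLD)=O(nL\Lambda^{15})$. For large $C_0$ this is less than $2^{\Lambda-1}$, so we have accounted for the whole execution.

\paragraph{Correctness.} When the answer is yes, all slacks are positive, so $y$ violates no constraint by more than $\delta/2$. Conversely, suppose $y^*$ satisfies all constraints received so far. Then its slacks $s_j^*=c_j-a_j^\top y^*$ are all at least $\delta/2$. By \eqref{eq:opt}, $\sum_jx_js_j^*=\sum_jx_js_j\le n$. So $w_j\le\frac43x_j\le8n/(3\delta)$ for all $j$, and the algorithm does not halt.

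\paragraph{Stability.} For $j\notin J$ we have $w_j(\hat s_j-s_j)=\hat r_j-r_j$. For $j\in J$ we have $(\hat r_j-r_j)^2\le4\rho^2$ and $h(w_j(\hat s_j-s_j))\le2h(\hat s_j/s_j-1)$. By \eqref{eq:window}, both sums in item 3 are at most $48\eta(t'-t)\le t'-t$.
\end{proof}

\section{Data structures for sparse updates}\label{sec:ds}

To run Algorithm~\ref{alg:ipm} we need the estimates $\tilde r$, and the exact value $r_i$ for a row being reweighted, since $1/s_i=w_i/(1+r_i)$.

\subsection{Tracking the deviations}

Let $\zeta=\eps/(10\Lambda)$. For a dyadic interval $I$ of times, let $\textsc{Changed}(I)$ be the set of rows whose deviations at the two ends of $I$ differ by at least $\zeta$.

\begin{lemma}\label{lem:track}
Start with $\tilde r=0$. Whenever a dyadic interval $I$ ends, set $\tilde r_j\gets r_j$ for all $j\in\textsc{Changed}(I)$. Then $\|\tilde r-r\|_\infty\le\eps/5$ at all times, and $\Ot(nL)$ entries are set in total.
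\end{lemma}
\begin{proof}
The time since $\tilde r_j$ was last set splits into at most $2\Lambda$ dyadic intervals, and $r_j$ changed by less than $\zeta$ over each. By Theorem~\ref{thm:ipm}, $|\textsc{Changed}(I)|\le|I|/\zeta^2$. Summing over $I$ gives the count.
\end{proof}

We keep the values $|\tilde r_j|$ in a priority queue. To compute $\textsc{Changed}(I)$ we need the state at the start of $I$. So for each of the $\Lambda$ lengths we keep a \emph{lagging copy} of the data structure, which catches up whenever a dyadic interval of that length ends.

\subsection{General programs}

Let $A$ be the $n\times d$ matrix of the constraints received so far, whether activated or not, padded with zero rows. Let $W=\mathrm{diag}(w)$. Let $E$ be diagonal, with $E_{jj}=0$ if row $j$ is still empty in Algorithm~\ref{alg:ipm} and $E_{jj}=w_j$ otherwise. For a fixed matrix $G$ with $O(n)$ rows, consider the following square linear system in $(\iota,y,p,r,x,\sigma)$:
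\begin{equation}\label{eq:system}
\iota=1,\quad p=Ay,\quad r=(Wc-\one)\iota-Ep,\quad x=E\one\iota-Er,\quad A^\top x=0,\quad\sigma=Gr .
\end{equation}
By \eqref{eq:opt}, its solution contains the current $y$ and $r$. This solution is one column of the inverse of the system's matrix.

A step changes $O(1)$ entries of that matrix. Receiving a constraint changes two entries per nonzero, and we make these changes while $E_{jj}=0$. The matrix stays invertible even partway through an update. Indeed, the homogeneous system reduces to $A^\top E'EAy=0$, where $E$ and $E'$ are the two copies of $E$, and $E'E$ is nonnegative and positive on the box rows.

\begin{lemma}[Explicit implementation]\label{lem:explicit}
Let $k=\lceil n^{0.529}\rceil$. After $O(n^{2.373})$ preprocessing, Algorithm~\ref{alg:ipm} can be run deterministically with $\tilde r=r$, in amortized time $O(nk)$ per step and per nonzero received. Each of the following can be done in $O(nk^2)$ additional time:
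\begin{enumerate}
\item receive up to $k$ dense constraints at once;
\item output $\Gamma=H^{-1}B^\top$ and $\Pi=B\Gamma$, where $B=EA$.
\end{enumerate}
\end{lemma}
\begin{proof}
This is the lazy scheme of \cite{San04}. Drop $\sigma$ from \eqref{eq:system}, and store the inverse of its matrix as of at most $k$ entry changes ago. By the Woodbury identity, a column of the current inverse takes $O(nk+k^{2.373})=O(nk)$ time. By Theorem~\ref{thm:rect}, any change of rank $O(k)$ can be applied to the stored inverse in $O(nk^2)$ time. This covers both $k$ entry changes and $k$ dense constraints. Finally, adding a vector $v$ to the right side of the equation for $r$ changes $y$ by $\Gamma v$ and $Ep$ by $\Pi v$. So both matrices can be read from the up-to-date inverse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
By Lemma~\ref{lem:reduce} it suffices to solve Problem~\ref{prob:inc}. The deterministic bound follows from Theorem~\ref{thm:ipm} and Lemma~\ref{lem:explicit}.

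For the randomized bound, draw for each $\ell<\Lambda$ a Gaussian sketch $G_\ell$ with $K_\ell=\Theta(2^\ell\Lambda/\zeta^2)$ rows. If $K_\ell\ge n$, use one shared identity matrix instead. Stack these matrices to form $G$, which has $O(n)$ rows. Maintain \eqref{eq:system} and its lagging copies with Theorem~\ref{thm:inverse}.

Let $I$ have length $2^\ell$, and let $v$ be the change in $r$ over $I$, so that $\|v\|^2\le2^\ell$. Read $G_\ell v$ with at most $2K_\ell$ queries, and compute $G_\ell^\top G_\ell v$ in $O(nK_\ell)$ time. By Lemma~\ref{lem:gauss}, this estimates every $v_j$ within $\zeta/4$ whp. Every row of $\textsc{Changed}(I)$ has an estimate of absolute value at least $3\zeta/4$, and at most $4\cdot2^\ell/\zeta^2$ rows do. We query these rows at both ends of $I$ and obtain $\textsc{Changed}(I)$ exactly.

Until a sketch fails, the execution agrees with the deterministic one in which $\textsc{Changed}$ is computed by brute force. That execution, including the adversary's choices, is independent of $G$. So Lemma~\ref{lem:gauss} and a union bound apply. Each interval costs $\Ot(|I|)$ queries, and in total there are $\Ot(nL+Z)$ updates and queries.
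\end{proof}

\subsection{Programs of small treewidth}

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
Rebalance the decomposition into a rooted binary tree of depth $O(\log n)$ with $O(n)$ bags of size $O(\tau)$, such that each old bag lies in a known new bag \cite{BH98}. Below each bag, hang a complete binary tree of depth $\lceil\log_2n\rceil$ consisting of copies of that bag. Each nonempty row gets its own leaf below its bag, and we store only the parts of these hanging trees that lead to rows. The box rows of a variable go below the highest bag containing it.

\paragraph{Steps.} For a node $\nu$, let $\partial\nu$ be the variables it shares with its parent. Take the terms of the objective in \eqref{eq:state} that belong to rows below $\nu$, and minimize their sum over the variables outside $\partial\nu$. Call the resulting quadratic $f_\nu$. At $\nu$ we store $f_\nu$, the sum of the children's quadratics, and the inverse of the Hessian block of this sum on the bag's variables outside $\partial\nu$. That block is positive definite because of the box rows.

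A step changes the Hessian at one leaf by rank at most one. A rank-one change to a matrix changes its Schur complement and the inverse of its eliminated block by rank at most one. So we can update each ancestor, including its linear term, in $O(\tau^2)$ time. Given $y$ on $\partial\nu$, we can compute $y$ on the bag of $\nu$ in $O(\tau^2)$ time. Hence any $r_j$ can be read in $\Ot(\tau^2)$ time.

\paragraph{Finding changed rows.} To compute $\textsc{Changed}(I)$, mark the root paths of all rows on which a step was taken during $I$. Walk down from the root in both the current structure and the lagging copy. At an unmarked node $\nu$, all rows below $\nu$ are the same at both times. So if $\Delta$ is the change in $y$ on $\partial\nu$, their squared changes in deviation sum to exactly $\Delta^\top(\nabla^2f_\nu)\Delta$. We continue below $\nu$ only if it is marked or this sum is at least $\zeta^2$.

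The walk reaches every row of $\textsc{Changed}(I)$. By Theorem~\ref{thm:ipm}, it visits $O(|I|/\zeta^2)$ nodes at each depth, so it takes $\Ot(|I|\tau^2)$ time. Summing over $I$ gives $\Ot(n\tau^2L)$.
\end{proof}

\section{Data structure for dense insertions}\label{sec:dense}

Throughout this section $k=\lceil n^{0.529}\rceil$, the sequence of constraints is fixed in advance, and Algorithm~\ref{alg:ipm} is run deterministically as in Lemma~\ref{lem:explicit}.

\begin{theorem}[Block routine]\label{thm:block}
Suppose Algorithm~\ref{alg:ipm} has processed all constraints so far without halting, and we are given its state together with $\Gamma$ and $\Pi$. There is a randomized routine that receives up to $k$ further constraints online and has the following properties whp.
\begin{enumerate}
\item After each constraint, it either gives up or outputs a point that violates no constraint by more than $\delta$.
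\item It does not give up on any constraint for which Algorithm~\ref{alg:ipm}, continued from the given state, would answer yes within $k$ steps.
\item Its total time is $\Ot(nk^2L^2)$.
\end{enumerate}
\end{theorem}

\subsection{Definitions}

The quantities $w,r,B,\Gamma,\Pi$ refer to the given state and stay fixed. Let $y_0$ be its point, and call its nonempty rows \emph{old}. Note that $\Gamma B=I$ and that $\Pi$ is an orthogonal projection. Write $\Pi^\perp=I-\Pi$.

For every constraint of the sequence, past or future, let $f_j=\Gamma^\top a_j\in\R^n$. We cannot afford to compute these vectors for new constraints. Column $j$ of $\Pi$ is $w_jf_j$ if $j$ is old, and zero otherwise.

Let $k'=\Theta(k\Lambda^3)$ and $K=\Theta(k'\Lambda)$, with sufficiently large constants. Draw a Gaussian sketch $G\in\R^{K\times n}$. By Lemma~\ref{lem:gauss} and a union bound, whp.
\begin{equation}\label{eq:rip}
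G\text{ embeds }\operatorname{span}\{f_j:j\in J\}\text{ for every set $J$ of at most $k'$ rows.}
\end{equation}
We search for points of the form
\[
y(z,u)=y_0+\Gamma(G^\top z+u),\qquad z\in\R^K,\ u\in\R^n .
\]
The routine keeps its own copy of the rows $(a_j,c_j)$ and a \emph{working set} $S\subseteq[n]$. With $\Omega=40k/\delta^2$, it minimizes
\[
F_S(z,u)=\frac12\|z\|^2+\frac12\|\Pi^\perp u\|^2+\|u\|_1+\frac\Omega2\sum_{j\in S}\Big(\big(a_j^\top y(z,u)-c_j\big)^+\Big)^2
\]
over all $z$ and all $u$ supported on $S$. To a point $(z,u)$ we associate
\begin{gather*}
\xi=(z,\Pi^\perp u),\qquad\lambda_j=\Omega\big(a_j^\top y(z,u)-c_j\big)^+\ \ (j\in S),\qquad g=\sum_{j\in S}\lambda_jf_j,\\
\pi=\Pi^\perp u+g,\qquad e=\Pi G^\top z-\Pi^\perp u .
\end{gather*}
The vector $\pi$ is the gradient in $u$ of the smooth part of $F_S$. For an old row $j\notin S$ we have $u_j=0$, and hence
\begin{equation}\label{eq:slack}
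w_j\big(c_j-a_j^\top y(z,u)\big)=1+r_j-e_j .
\end{equation}

Let stars denote a minimizer. Optimality in $z$ gives $z^*=-Gg^*$. The function $F_S-\frac12\|\xi\|^2$ is convex, and each penalty term is a convex function of $a_j^\top y$ with an $\Omega$-Lipschitz derivative. So every $(z,u)$ satisfies
\begin{equation}\label{eq:strong}
F_S(z,u)\ge\min F_S+\frac12\|\xi-\xi^*\|^2+\frac1{2\Omega}\|\lambda-\lambda^*\|^2 .
\end{equation}
In particular, $\xi^*,\lambda^*,\pi^*$ and $e^*$ do not depend on the choice of minimizer.

\subsection{Existence of a cheap feasible point}

\begin{lemma}\label{lem:witness}
Consider the longest run of further constraints for which Algorithm~\ref{alg:ipm} would answer yes within $k$ steps. Give these rows the right sides $b_j+\delta/2$, and leave later rows empty. Then $\min F_{[n]}\le5k/2$ whp.
\end{lemma}
\begin{proof}
Let $\hat y$ be the point of Algorithm~\ref{alg:ipm} after the last of these answers, and let $J$ be the set of at most $k$ rows it activated or reweighted on the way. Both are independent of $G$. Put $v=B(\hat y-y_0)$, so that $\hat y=y_0+\Gamma v$ and $\Pi v=v$. The right sides of old rows do not change, so Theorem~\ref{thm:ipm} gives $\sum_jh(v_j)\le k$. Let $u$ consist of the entries of $v$ of absolute value more than $1$, and let $v'=v-u$. Then
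\[
\|u\|_1+\|v'\|^2\le k\qquad\text{and}\qquad\|\Pi^\perp u\|=\|\Pi^\perp v'\|\le\|v'\| .
\]

Let the columns of $Q$ be an orthonormal basis of the span of $v'$ and $\{f_j:j\in J\}$. Whp.\ $G$ embeds this subspace. Set
\[
z=GQ\,(Q^\top G^\top GQ)^{-1}Q^\top v' .
\]
Then $\|z\|\le2\|v'\|$ and $Q^\top G^\top z=Q^\top v'$. Therefore $y(z,u)=\hat y+\Gamma\chi$, where $\chi=(I-QQ^\top)G^\top z$.

For $j\in J$ we have $f_j^\top\chi=0$, so row $j$ has the same positive slack at $y(z,u)$ as at $\hat y$. Any other nonempty row is old and has kept its weight, so its slack at $\hat y$ is at least $3/(4w_j)$. The vector $z$ depends only on $GQ$, which is independent of $G(I-QQ^\top)$. Also $\|w_jf_j\|\le1$. So, given $GQ$, the number $w_jf_j^\top\chi$ is a centered Gaussian of variance at most $\|z\|^2/K\le4k/K$. Whp.\ all these numbers are at most $1/4$.

Thus no penalty is incurred, and $F_{[n]}(z,u)\le\frac52\|v'\|^2+\|u\|_1\le5k/2$.
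\end{proof}

\subsection{Maintaining the working set}

Let $\eta_0=1/1800$. The routine starts with $S=\emptyset$, for which the minimizer is zero. When a constraint $a^\top y\le b$ arrives, it takes an empty row $j$, adds $j$ to $S$, and sets $a_j=a$ while keeping $c_j=C$. It then repeats the following \emph{move} until $c_j=b+\delta/2$.
\begin{enumerate}
\item Lower $c_j$, but not below $b+\delta/2$, so that $\min F_S$ increases by at most $\eta_0$. Unless $c_j$ reaches $b+\delta/2$, make the increase at least $\eta_0/2$.
\item Compute an approximate minimizer of $F_S$, for which the value, $\xi$, $g$, $\pi$ and $e$ are within $0.01$ of those of an exact one. If its value exceeds $3k$, give up.
\item Add to $S$ every index $i$ for which the computed $|\pi_i|$ or $|e_i|$ exceeds $1/2$.
\end{enumerate}
It then outputs $y(z,u)$ for the last computed point.

\begin{lemma}\label{lem:working}
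Assume \eqref{eq:rip}. The routine makes $O(k)$ moves, and $|S|\le k'$ and $\min F_S=\min F_{[n]}$ hold throughout. Every output violates no constraint by more than $\delta$.
\end{lemma}
\begin{proof}
Call $S$ \emph{safe} if $|\pi^*_i|,|e_i^*|\le0.7$ for all $i\notin S$. In that case the rows outside $S$ are satisfied at a minimizer, by \eqref{eq:slack} or because they are empty. Also $u_i=0$ meets the optimality condition $|\pi_i|\le1$ for $i\notin S$. So a minimizer of $F_S$ also minimizes $F_{S'}$ for every $S'\supseteq S$, with the same value and the same $\xi^*,\pi^*,e^*$.

At a point of value at most $5k$, the rows in $S$ are violated by at most $\delta/2$, by the choice of $\Omega$. Together with \eqref{eq:slack}, this proves the claim about outputs as long as $S$ is safe. It also shows that $\|y\|_\infty\le2R$ at a minimizer. So filling in a new row with $c_j=C$ leaves the minimizer in place.

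\paragraph{Stability.} Consider two minimizers, taken at times when $|S|\le k'$, and write $\Delta$ for differences between them. We have $\Delta z=-G\Delta g$, and $\Delta g$ lies in the span of the $f_j$ in the later working set. So $\|\Delta g\|\le2\|\Delta z\|$ by \eqref{eq:rip}. For any set $J$ of at most $k'$ rows, \eqref{eq:rip} also shows that the columns of $G\Pi$ indexed by $J$ form a matrix of operator norm at most $2$. Hence
\begin{equation}\label{eq:lip}
\|\Delta\pi\|\le3\|\Delta\xi\|\qquad\text{and}\qquad\|(\Delta e)_J\|\le3\|\Delta\xi\| .
\end{equation}

Before a move, $|\pi_i^*|,|e_i^*|\le0.51$ for all $i\notin S$. Lowering $c_j$ increases $F_S$ pointwise. So \eqref{eq:strong}, applied to the old function at the new minimizer, gives $\|\Delta\xi\|^2\le2\eta_0$. By \eqref{eq:lip}, every $\pi_i^*$ and $e_i^*$ changes by at most $0.1$. Thus $S$ stays safe as long as $|S|\le k'$.

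It follows that the minimum never decreases, and the routine gives up before it exceeds $3k+1$. All but $k$ moves raise it by at least $\eta_0/2$, so there are $O(k)$ moves.

\paragraph{Size of the working set.} Suppose some move is the first to make $|S|>k'$. Then we can choose a set $J$ of $k'-k$ indices that were added in item 3 of this or an earlier move. The function $F_{[n]}$ increases pointwise over time, and its minimum grows by at most $\eta_0$ per move. So by \eqref{eq:strong}, any $t$ consecutive moves have $\|\Delta\xi\|^2\le2\eta_0t$. By \eqref{eq:lip}, they change the vector $(\pi^*_J,e^*_J)$ by at most $36\eta_0t$ in squared norm.

This vector starts at zero, and each $i\in J$ has $|\pi_i^*|$ or $|e_i^*|$ at least $0.49$ at some time. Lemma~\ref{lem:swing} gives $|J|=O(k\Lambda^3)$, with an absolute constant. This contradicts the choice of $k'$.
\end{proof}

\subsection{Runtime}

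\begin{proof}[Proof of Theorem~\ref{thm:block}]
Item 1 is part of Lemma~\ref{lem:working}. While the routine handles the constraints in item 2, Lemmas~\ref{lem:witness} and \ref{lem:working} give $\min F_S=\min F_{[n]}\le5k/2$, so it does not give up. It remains to bound the time.

\paragraph{Setting up the programs.} Draw a second, independent sketch $G'\in\R^{K\times n}$. Compute $\Gamma G^\top$, $\Pi G^\top$ and $\Gamma G'^\top$ in $\Ot(nk^2)$ time by Theorem~\ref{thm:rect}. To write down $F_S$ we need the submatrix of $\Pi$ on $S$, and for each $j\in S$ the number $a_j^\top y_0$, the vector $Gf_j=(\Gamma G^\top)^\top a_j$, and the entries $(f_j)_i$ for $i\in S$. Each vector costs $O(nK)$ and each entry costs $O(n)$. As $S$ only grows, the total is $\Ot(nk^2)$.

\paragraph{Solving the programs.} Introduce a variable for each $|u_i|$ and each violation. Minimizing $F_S$ is then a convex quadratic program with $O(K)$ variables and inequalities. Since $\|\Gamma\|\le4R$, its data and minimizers are bounded by $e^{O(L)}$ whp. So we may add a bounding box of that size, and an interior point is obtained by making the new variables large. The standard barrier method \cite{NN94} reaches additive error $e^{-O(L)}$ in $O(\sqrt KL)$ Newton steps, hence in $O(K^{2.873}L)=\Ot(nkL)$ time. By \eqref{eq:strong}, this accuracy suffices for item 2 of a move.

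As a function of $c_j$, the minimum is monotone and $e^{O(L)}$-Lipschitz. So item 1 of a move can be done by binary search with $O(L)$ such solves.

\paragraph{Updating the working set.} At the computed point, the vectors $y(z,u)$, $\Pi^\perp u$, $e$ and $\alpha=\sum_{j\in S}\lambda_ja_j$ each take $\Ot(nk)$ time. It remains to find the large entries of $\pi=\Pi^\perp u+g$, where $g=\Gamma^\top\alpha$.

We have $\|g\|^2=O(k)$ and $\|\pi\|^2=O(k)$ by \eqref{eq:rip}. We compute $G'^\top G'g=G'^\top(\Gamma G'^\top)^\top\alpha$ in $O(nK)$ time. By Lemma~\ref{lem:gauss}, this determines each $\pi_i$ within $0.1$ whp. Only $O(k)$ indices have an estimate of absolute value at least $0.4$, and we evaluate each of them exactly in $O(n)$ time. This finds exactly the indices with $|\pi_i|>1/2$. As in the proof of Theorem~\ref{thm:sparse}, the execution does not depend on $G'$ until an estimate fails, so the use of Lemma~\ref{lem:gauss} is valid.

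Each of the $O(k)$ moves therefore costs $\Ot(nkL^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
By Lemma~\ref{lem:reduce} it suffices to solve Problem~\ref{prob:inc}. All answers are yes until the first no, after which nothing remains to be done. So an adversary who sees only the answers can be replaced by the fixed sequence it would produce if every answer were yes.

Run Algorithm~\ref{alg:ipm} on the initial constraints, and then proceed in blocks. At the start of a block, compute $\Gamma$ and $\Pi$ by Lemma~\ref{lem:explicit} and start the block routine with fresh randomness. Answer yes whenever it outputs a point. The block ends when the routine gives up or has handled $k$ constraints. At that moment, pass the block's constraints to Algorithm~\ref{alg:ipm} in one batch and let it process them. If it halts, the constraints received so far are infeasible, and every answer not yet given is no. Otherwise its point satisfies them within $\delta/2$, and we use that point if an answer is still due.

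Each block but the last contains $k$ constraints or, by Theorem~\ref{thm:block}, more than $k$ steps of Algorithm~\ref{alg:ipm}. By Theorem~\ref{thm:ipm} there are $\Ot(nL/k)$ blocks. Each costs $\Ot(nk^2L^2)$, apart from the $\Ot(nL)$ steps of Algorithm~\ref{alg:ipm}, which cost $O(nk)$ each.The state at the start of a block is independent of that block's sketches, so a union bound over the blocks applies. The total time is $\Ot(n^2kL^3)=\Ot(n^{2.529}L^3)$.
\end{proof}

\end{document}
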